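\documentclass[a4paper]{amsart}
\usepackage[textwidth=15cm,top=3cm,bottom=3cm,hcentering]{geometry}
\usepackage{amsmath,amssymb,amsthm,tikz-cd}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\newtheorem*{corollary*}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\Conf}{\mathrm{Conf}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Top}{\mathrm{Top}}
\newcommand{\STop}{\mathrm{STop}}
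\newcommand{\GT}{\mathrm{GT}}
\newcommand{\con}{\mathsf{con}}
\newcommand{\Aa}{\mathcal{A}}
\newcommand{\Dd}{\mathcal{D}}
\newcommand{\Ee}{\mathcal{E}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\Pp}{\mathcal{P}}
\newcommand{\Qq}{\mathcal{Q}}
\newcommand{\Xx}{\mathcal{X}}
\newcommand{\Zz}{\mathcal{Z}}
\newcommand{\bF}{\mathbf{F}}

\title{On the homotopy type of configuration spaces away from the prime 2}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every odd prime $\ell$, we show that the $\ell$-adic homotopy type of a simply-connected closed smooth manifold determines the $\ell$-adic homotopy types of all its configuration spaces. The same holds over $\QQ$, and homotopy equivalent manifolds have equivalent configuration spaces once $2$ is inverted. The proof rests on an Adams conjecture for the little discs operad, which we deduce from Galois symmetries. The prime $2$ is left open.
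\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

For a manifold $M$, let $\Conf_n(M)\subset M^n$ be the space of $n$-tuples of distinct points. It is conjectured that homotopy equivalent simply-connected closed manifolds have homotopy equivalent configuration spaces. Simple connectivity cannot be dropped, as Longoni and Salvatore showed \cite{LS}. The loop space of $\Conf_n(M)$ is known to be a homotopy invariant of $M$ \cite{Levitt}, and so is its suspension spectrum \cite{AK,Knudsen,Malin}.

More is known in characteristic zero. Kriz and Totaro \cite{Kriz,Totaro} treated smooth projective varieties. Idrissi \cite{Idr19} and Campos--Willwacher \cite{CW} proved the conjecture for real homotopy types, and Willwacher \cite{Wil} obtained rational models for parallelized manifolds. The general rational question appears in \cite[\S39, Problem 8]{FHT}.

Two recent papers reach torsion information. Cirici and Horel \cite{CH} give tame models for the configuration spaces of varieties of Tate type. For a simply-connected variety of this kind, they deduce that the $\ell$-completion of the configuration space is determined by the cohomology ring and the diagonal class, provided $\ell$ exceeds a bound that grows with $n$. Idrissi \cite{Idr26} proves the conjecture for $\kappa$-connected smooth $d$-manifolds when $n\leq\kappa$. For arbitrary $n$ he proves invariance of the Postnikov section in degree $(\max(2,\kappa)+1)(d-2)$.

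\medskip

In this paper we settle the conjecture for smooth manifolds at every odd prime. We need no algebraic structure on the manifold, and no bound on the number of points or on the degree.

\begin{thmintro}[Theorem \ref{thm:A}]
Let $L$ be completion at an odd prime, or rationalization. Let $M$ and $N$ be simply-connected closed smooth manifolds with $LM\simeq LN$. Then for every $n$ there is a $\Sigma_n$-equivariant equivalence
\[L\Conf_n(M)\simeq L\Conf_n(N).\]
\end{thmintro}

In particular, at an odd prime, all the tame homotopy types of $\Conf_n(M)$ considered in \cite{CH} depend only on the $\ell$-completion of $M$. For an actual homotopy equivalence, the odd primes can be assembled.

\begin{thmintro}[Theorem \ref{thm:B}]
If $M$ and $N$ are homotopy equivalent simply-connected closed smooth manifolds, then $\Conf_n(M)[\frac12]\simeq\Conf_n(N)[\frac12]$ equivariantly, for every $n$.
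\end{thmintro}

For varieties, this removes from the $\ell$-adic statement of \cite{CH} both the Tate hypothesis and the dependence of $\ell$ on $n$.

\begin{corollary*}[Corollary \ref{cor:kahler}]
Let $X$ and $Y$ be simply-connected compact K\"ahler manifolds with isomorphic rational cohomology rings. Outside a finite set of primes that does not depend on $n$, the $\ell$-completions of $\Conf_n(X)$ and $\Conf_n(Y)$ are equivalent for all $n$.
\end{corollary*}

Let us describe the proof. Where points of a configuration collide, $\Conf_n(M)$ sees the bundle of little discs operads $E_{TM}$ associated with the tangent bundle. A homotopy equivalence need not preserve $TM$, only its sphere bundle. Our first step shows that this is enough.

\begin{thmintro}[Theorem \ref{thm:C}]
Let $L$ be as in Theorem A and $d\geq4$. Let $\xi$ and $\xi'$ be oriented vector bundles of rank $d$ over a complex of dimension at most $d-2$. Every fibrewise equivalence $LS(\xi)\simeq LS(\xi')$ is the arity two part of a fibrewise equivalence of operads $LE_\xi\simeq LE_{\xi'}$.
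\end{thmintro}

As in Sullivan's proof of the Adams conjecture \cite{Sullivan}, the equivalences come from Galois symmetries. We use the Grothendieck--Teichm\"uller action on little discs due to Boavida de Brito and Horel \cite{BH}, whose interaction with rotations is also exploited in \cite{BCH}. Reducing to plane bundles goes back to Segal \cite{Segal} and Priddy \cite{Priddy}. The difficulty is to do this without increasing the rank, and for that we use $E_\infty$-cells in the manner of \cite{GKRW}.

The second step shows that there are no further obstructions. It is valid at all primes, and integrally. Write $W$ and $W'$ for the complements of open discs in $M$ and $N$.

\begin{thmintro}[Theorem \ref{thm:D}]
Let $L$ be completion at any prime or localization at any set of primes, and let $d\geq 4$. An equivalence $LM\simeq LN$ of simply-connected closed smooth $d$-manifolds gives rise to an equivalence $\theta_0$ between the localized tangent sphere bundles of $W$ and $W'$. If $\theta_0$ extends to the bundles of little discs operads in arities $\leq n+1$, then $L\Conf_n(M)\simeq L\Conf_n(N)$.
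\end{thmintro}

We construct maps of configuration spaces together with equivalences between the complements of configurations, using Weiss's manifold calculus \cite{Weiss}. The idea of comparing embeddings with Poincar\'e embeddings is that of Goodwillie and Klein \cite{GK}. The connectivity estimate we need is a homotopy-theoretic counterpart of Goodwillie's disjunction lemma \cite{Goodwillie}, and we prove it directly. A related gain of $d-2$ degrees, also obtained from Whitehead products of meridians, is the key estimate of \cite{Idr26}.

\subsection*{Perspectives}
We do not prove the conjecture at the prime $2$, where the results of \cite{Idr26} go beyond ours. By Remark \ref{rem:two}, the full conjecture for smooth manifolds would follow from Theorem C for $2$-completion. Unlike \cite{CH}, we prove invariance without producing algebraic models.

\subsection*{Organization of the paper}
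Section \ref{sec:adams} proves Theorem C. Section \ref{sec:punct} contains two connectivity estimates for punctured manifolds, which are used in Section \ref{sec:conf} to prove Theorem D. These two sections do not depend on Section \ref{sec:adams}. Section \ref{sec:main} deduces Theorems A and B.

\subsection*{Conventions}
Limits, colimits, fibres and group actions are meant homotopically. A map is $j$-connected if its fibres are $(j-1)$-connected. We write $Q=\Omega^\infty\Sigma^\infty$, and $t_{\leq j}$ for Postnikov sections. We fix $d\geq4$ and put
\[c=d-2.\]
The functor $L$ is Bousfield localization, either at $H_*(-;\FF_\ell)$, in which case $\Lambda=\ZZ_\ell$, or at $H_*(-;\Lambda)$ for a subring $\Lambda\subset\QQ$. It preserves finite products, and fibre sequences of connected nilpotent spaces. On simply-connected spaces of finite type it tensors the homotopy groups with $\Lambda$ \cite{BK}.

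\section{An Adams conjecture for little discs}\label{sec:adams}

In this section $L$ is completion at an odd prime $\ell$, or rationalization. We fix a positive integer $q$ generating $(\ZZ/\ell^2)^\times$, and take $q=2$ in the rational case.

\subsection{Local operads}
By an operad we mean an $\infty$-operad. The Boardman--Vogt tensor product is a closed symmetric monoidal structure on operads \cite[\S2.2.5]{HA}, \cite{BS}, with internal hom $\mathrm{Alg}_\Pp(\Qq)$. Call an operad \emph{local} if its spaces of operations are $L$-local. Applying $L$ to the spaces of operations gives a left adjoint, also written $L$, to the inclusion of local operads.

\begin{lemma}\label{lem:local}
The localization $L$ of operads is symmetric monoidal. If $\Qq$ is local with contractible space of colours, then $\Map(\Pp,\Qq)$ is $L$-local for all $\Pp$.
\end{lemma}

\begin{proof}
For the first claim it suffices that $\mathrm{Alg}_\Pp(\Qq)$ be local whenever $\Qq$ is. Local operads are closed under limits, and operads are generated under colimits by the corollas and the trivial operad. For such $\Pp$, the spaces of operations of $\mathrm{Alg}_\Pp(\Qq)$ are finite limits of those of $\Qq$. The second claim reduces to the same generators, for which it is clear.
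\end{proof}

For a Euclidean space $V$ we use Steiner's model of the little discs operad \cite{Steiner}. A point of $E_V(k)$ is a $k$-tuple of paths of topological embeddings $V\to V$, which start at the identity and end at embeddings with disjoint images. Thus $E_V(k)\simeq\Conf_k(V)$, and homeomorphisms of $V$ act by conjugation. Products of embeddings give strictly associative and symmetric pairings, which exhibit $E_{V\times V'}$ as $E_V\otimes E_{V'}$ by additivity \cite[\S5.1.2]{HA}. So $V\mapsto LE_V$ is a symmetric monoidal functor to unital local operads. Putting $B_j=B\Aut(LE_j)$, we get maps of $E_\infty$-spaces
\[\coprod_{m\geq 0}BSO(2m)\longrightarrow\mathbf T:=\coprod_{m\geq0}B\STop(2m)\longrightarrow\mathbf B:=\coprod_{m\geq0}B_{2m}.\]
We call $2m$ the \emph{rank}.

Let $\widetilde B_d$ be the universal cover of $B_d$. By Lemma \ref{lem:local} the components of $\Aut(LE_d)$ are local, so $\widetilde B_d$ is local. Hence $BSO(d)\to\widetilde B_d$ extends over $LBSO(d)$, and any map $\xi\colon X\to LBSO(d)$ defines a bundle of operads $LE_\xi$. Restriction to arity two gives a map $\widetilde B_d\to LBSG(d)$, where $SG(d)$ is the monoid of degree one self-maps of $S^{d-1}$. On $B\STop(d)$ it classifies the usual spherical fibration.

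\subsection{Galois symmetries}
Let $\GT$ be the pro-$\ell$, respectively rational, Grothendieck--Teichm\"uller group. Its cyclotomic character $\chi\colon\GT\to\Lambda^\times$ is surjective \cite{Drinfeld,BH}.

\begin{theorem}[Boavida de Brito--Horel]\label{thm:BH}
There is a connected space $\Aa$ with fundamental group $\GT$ and universal cover $K(\Lambda,2)$, such that $\GT$ acts on $\pi_2\Aa$ through $\chi$. There is a map $\iota\colon BSO(2)\to\Aa$ inducing $\ZZ\subset\Lambda$ on $\pi_2$. For each $e\geq1$ there is a map
\[\mu\colon\Aa\times BO(e)\longrightarrow B_{e+2}\]
whose restriction to $BSO(2)\times BO(e)$ is the standard one. An element $\tau\in\GT$ acts with degree $\chi(\tau)$ in arity two.
\end{theorem}

This is the construction behind \cite[Theorems E and E$'$]{BH} with its naturality made explicit, so we recall it. The group $\GT$ acts on the completed operad of parenthesized braids, a model for the completion of $E_2$. The circle acts through the full twists, which form an operadic natural automorphism of the identity functor. Such an automorphism is determined by its component in arity two, so $\tau$ conjugates it to its $\chi(\tau)$-th power. Let $\Aa$ be the classifying space of the $2$-group formed by $\GT$ and the $\Lambda$-powers of the full twist. This $2$-group acts on the completion, in pro-spaces, of the configuration category $\con(\RR^2)$.

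The equivalence $\con(\RR^2)\boxtimes\con(\RR^e)\simeq\con(\RR^{e+2})$ of \cite{BWprod} is natural for homeomorphisms of the two factors, and by \cite{BH} it persists after completion. Passing to the limit of the pro-spaces, we get a map from $\Aa\times BO(e)$ to $B\Aut(L\con(\RR^{e+2}))$. This last space is $B_{e+2}$ by \cite[Theorem 7.5]{BWconf}.

\medskip

Put $P=BO(2)$ and let $V$ be the tautological bundle. Let $V_q$ be its pullback along the endomorphism of $O(2)$ that raises rotations to the $q$-th power and fixes a reflection. Let $a,b\colon P\to BSO(4)$ be the based maps classifying
\[V\oplus\det V\oplus\RR\qquad\text{and}\qquad V_q\oplus\det V\oplus\RR.\]

\begin{lemma}\label{lem:ab}
The maps $a$ and $b$ become based homotopic in $t_{\leq j}\widetilde B_4$, for every $j$.
\end{lemma}

\begin{proof}
We first restrict to $BSO(2)$. Choose $\tau$ with $\chi(\tau)=q$. Based maps $BSO(2)\to\Aa$ are classified by their effect on $\pi_2$. So $\iota$ is freely homotopic to its composite with the $q$-th power map, by a homotopy along which the base point traces the loop $\tau$. Applying $\mu(-,*)$ gives a free homotopy from $a$ to $b$ in $B_4$, with track $\mu(\tau,*)$.

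The loop $\tau^{-1}$ also gives a self-homotopy $\mu(\tau^{-1},-)$ of the map $BSO(2)\to B_4$ classifying $\RR^2\oplus V$. This map is based homotopic to $a$, because exchanging the two planes is an element of $SO(4)$. Concatenating, we get a homotopy from $a$ to $b$ with trivial track. Hence $a\simeq b$ as maps $BSO(2)\to\widetilde B_4$.

Now let $Y=t_{\leq j}\widetilde B_4$. We have $\Map(P,Y)=\Map(BSO(2),Y)^{hC_2}$. Each component of $\Map(BSO(2),Y)$ is nilpotent and has finitely many nonzero homotopy groups, all uniquely $2$-divisible. So the homotopy fixed points of an invariant component are connected, and $[P,Y]\to[BSO(2),Y]$ is injective. Free and based homotopy classes agree since $Y$ is simply-connected.
\end{proof}

\subsection{Attaching cells}
We now impose the relation $a=b$ universally. We will use the following classical facts.

\begin{enumerate}
\item[(F1)] The maps $BSO(j)\to BSO(j+1)$ and $B\STop(j)\to B\STop(j+1)$ are $j$-connected \cite[Essay V]{KS}, \cite[\S8.7]{FQ}. The map $SG(d)/SO(d)\to G/O$ is $(2d-3)$-connected \cite{Haefliger}.
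\item[(F2)] There is a splitting $L(G/O)\simeq LBSO\times C$, where $C$, the cokernel of $J$, has finite homotopy groups and is a point in the rational case. The image of $\pi_{4i}L(G/O)$ in $\pi_{4i}LBSO=\Lambda$ is generated by $q^{2i}-1$. The inclusion of $C$ lifts to $L(\Top/O)$, because $L(G/\Top)\simeq LBSO$ and $C$ has trivial reduced $K$-theory. See \cite[Chapters 4 and 5]{MM} and \cite{HS}.
\item[(F3)] The canonical map $Q(BSO(2))\to BU$ has a section \cite{Segal}.
\end{enumerate}

Let $\mathrm{Fr}(X)$ be the free $E_\infty$-space on a space $X$ placed in rank $4$. Define $\mathbf R=\coprod_mR_{2m}$ as the pushout of $E_\infty$-spaces
\[\mathrm{Fr}(P\wedge I_+)\longleftarrow\mathrm{Fr}(P\vee P)\xrightarrow{\ (a,b)\ }\mathbf T.\]
By Lemma \ref{lem:ab}, the map $\mathbf T\to t_{\leq d}\mathbf B$ extends over $\mathbf R$. Let $R_\infty$ be the colimit of the spaces $R_{2m}$ under addition of $\RR^2$.

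\begin{proposition}\label{prop:R}
\begin{enumerate}
\item Each $R_{2m}$ is simply-connected, and $LR_{2m}\to LR_\infty$ is $2m$-connected.
\item The map $BSO\to R_\infty$ is an infinite loop map with fibre $\Top/O\times QP$. The map from $QP$ to $BSO$ is the infinite loop extension of $b-a$.
\end{enumerate}
\end{proposition}

\begin{proof}
The cylinder $P\wedge I_+$ is obtained from $P\vee P$ by attaching cells of dimension at least $2$, and the quotient is $\Sigma P$. We use the standard filtration of a cell attachment, by the number of factors lying in the new cells \cite{GKRW}. It is an exhaustive filtration of $\mathbf R$ by $\mathbf T$-modules, starting with $\mathbf T$. The $j$-th stage is obtained from the previous one by attaching cells of dimension at least $2j$, with quotient
\[\mathbf T_+\wedge(\Sigma P)^{\wedge j}_{h\Sigma_j},\]
where the second factor has rank $4j$. In particular each $R_{2m}$ is simply-connected.

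Take homology with coefficients in $\FF_\ell$, respectively $\QQ$. The cohomology of $P$ is polynomial on $p_1$, so the second factor has homology in degrees $\geq5j$. By (F1), the cofibre of stabilization on $\mathbf T$ has, in rank $2i$, homology in degrees $\geq2i-1$. Therefore $H_*(R_{2m},R_{2m-2})$ is concentrated in degrees at least
\[\min_{j\geq 0}\ (2m-4j-1+5j)=2m-1.\]
This proves (1).

As $R_\infty$ is simply-connected, the group completion theorem identifies it with the base component of the group completion of $\mathbf R$. Group completion preserves pushouts. So the spectrum of $\mathbf R$ is the cofibre of the map $b-a$ from $\Sigma^\infty P$ to the spectrum of $\mathbf T$. This map factors through the spectrum of $\coprod BSO(2m)$, which gives the splitting of the fibre in (2).
\end{proof}

\subsection{Lifting fibre homotopy equivalences}

\begin{theorem}\label{thm:C}
Let $X$ be a CW complex of dimension at most $d-2$, and let $\xi\colon X\to BSO(d)$ and $\xi'\colon X\to LBSO(d)$ be maps. Every fibrewise equivalence $LS(\xi)\to LS(\xi')$ is homotopic to the arity two part of a fibrewise equivalence $LE_\xi\to LE_{\xi'}$.
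\end{theorem}

\begin{proof}
We may assume that $X$ is connected. For dimension reasons $\xi\cong\RR^2\oplus\eta$. By Theorem \ref{thm:BH}, $LE_\xi$ therefore has automorphisms of every degree in $\Lambda^\times$. So we may assume that the given equivalence has degree one.

Put $O_j=LBSO(j)$, $B=t_{\leq d}\widetilde B_d$ and $G_d=t_{\leq d}LBSG(d)$. The data amount to a map $X\to O_d\times_{G_d}O_d$, and we must lift it to $O_d\times_BO_d$. The truncations are harmless because of the dimension of $X$.

Let $r$ be the even number among $d-1$ and $d$. The space $R_r$ is simply-connected and $B$ is local. So the extension of $\mathbf T\to t_{\leq d}\mathbf B$ over $\mathbf R$, followed by tensoring with $E_{d-r}$, gives a map $LR_r\to B$ that is standard on $B\STop(r)$. We obtain maps
\[O_r\times_{LR_r}O_r\longrightarrow O_d\times_BO_d\longrightarrow O_d\times_{G_d}O_d.\]
It suffices to find a space $T$ over the left-hand term whose map to the right-hand term is $(d-2)$-connected.

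Let $F_r$ be the fibre of $O_r\to LR_r$, and let $F=L(\Top/O)\times LQP$ be the fibre of $LBSO\to LR_\infty$. By (F1) and Proposition \ref{prop:R}, the map $F_r\to F$ is $(r-1)$-connected. Stabilizing and subtracting extends it to a map $\delta\colon O_r\times_{LR_r}O_r\to F$.

Let $s\colon BSO\to BU\to Q(BSO(2))\to QP$ be the composite of complexification, the section (F3), and the inclusion. The $q$-th power map acts on $\pi_{4i}Q(BSO(2))\otimes\QQ=H_{4i}(BSO(2);\QQ)$ by $q^{2i}$. It follows that
\begin{equation}\label{eq:s}
(b-a)\circ s\quad\text{acts on }\pi_{4i}BSO\text{ by }\ 2(q^{2i}-1).
\end{equation}
Together with the lift in (F2), $s$ defines a map $K:=C\times LBSO\to F$. Let $T$ be the pullback of this map along $\delta$.

The first projections make $T\to O_d\times_{G_d}O_d$ a map over $O_r\to O_d$, which is $(d-1)$-connected. On fibres it is a map $\alpha$ from $K_r:=K\times_FF_r$ to the fibre of $O_d\to G_d$. In degrees $j\leq d-2$ the homotopy groups of the latter are those of $L(G/O)$, by (F1). It remains to show that $\alpha$ is $(d-2)$-connected. We make two observations.
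\begin{itemize}
\item For $j\leq r-1$, a class in $\pi_jC$ lifts to $L(\STop(r)/SO(r))$, by (F1) and (F2). It thus defines a class in $\pi_jK_r$. Since $LR_r\to G_d$ is standard on $B\STop(r)$, the map $\alpha$ sends this class to the original element of $\pi_jC\subset\pi_jL(G/O)$.
\item For $j\leq r-2$ we have $\pi_jK_r=\pi_jC\oplus\pi_jLBSO$. The map $\alpha$ lies over $O_r\to O_d$. So on the second summand, its composite with $\pi_jL(G/O)\to\pi_jLBSO$ is given by \eqref{eq:s}. By (F2), this summand maps isomorphically onto $\pi_jL(G/O)$ modulo torsion.
\end{itemize}
Hence $\pi_j(\alpha)$ is an isomorphism for $j\leq r-2$, which suffices if $d$ is even. If $d$ is odd, the remaining degree $j=d-2=r-1$ is odd. Then $\pi_jL(G/O)=\pi_jC$, and $\pi_j(\alpha)$ is onto by the first observation.
\end{proof}

\section{Puncturing homotopy equivalences}\label{sec:punct}

In this section and the next, $L$ is arbitrary. We study the ways in which an equivalence of manifolds can be made to preserve the complement of a disc, and how this depends on discs removed earlier.

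\subsection{One puncture}
Let $Y$ be a compact simply-connected smooth $d$-manifold with non-empty boundary. Let $U$ be a closed disc in its interior, with centre $x$, and put $Y^\circ=Y\setminus\operatorname{int}U$. Since $Y^\circ\simeq Y\vee S^{c+1}$, the fibre of $Y^\circ\to Y$ over $x$ is
\[F(Y)\simeq S^{c+1}\wedge(\Omega Y)_+.\]
It is obtained from $\partial U$ by attaching cells of dimension at least $c+2$.

\begin{definition}
Let $(Y',U',x')$ be a second such triple. Let $g\colon Y\to LY'$ be an $L$-equivalence sending $U$ to $x'$, together with a lift of $g|_{\partial Y}$ to $LY'^\circ$. A \emph{puncturing} of $g$ consists of a map $\theta\colon\partial U\to L\partial U'$ and a lift of $g|_{Y^\circ}$ to $LY'^\circ$, equal to $\theta$ on $\partial U$ and to the given lift on $\partial Y$. We write $Z(Y,g)$ for the space of puncturings, and $Z(Y)$ when $g$ is the localization map of $Y$.
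\end{definition}

Thus a puncturing is a section over $Y^\circ$, with boundary conditions, of the pullback $\Ee\to Y$ of $LY'^\circ\to LY'$. Let $\bF$ be the parametrized spectrum over $Y$ whose fibre at $z$ is the localization of the fibre of $\Sigma^\infty_+\Ee_z\to\Sp$. The manifold $Y'$ is obtained from $Y'^\circ$ by coning off $\partial U'$, and $g$ induces $L$-equivalences on path spaces. Hence
\[\bF_z\simeq L\big(\Sp^{d-1}\wedge\mathrm{Path}_Y(z,x)_+\big),\]
that is, $\bF$ is the localization of the spectrum induced from $\Sp^{d-1}$ at the point $x$. Poincar\'e duality identifies the sections of $\bF$ over $Y^\circ$ relative to the boundary with the homology of $Y^\circ$ with coefficients in $\bF\wedge\Sp^{-TY}$. So
\begin{equation}\label{eq:PD}
\Gamma(Y^\circ,\partial Y^\circ;\bF)\simeq L\Sigma^{-1}\Sigma^\infty_+F(Y).
\end{equation}
When $g$ is the localization map, this equivalence is natural for codimension zero embeddings of $Y$, which act on the left by extension by zero.

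For a space $E$, let $Q_1E$ be the fibre of $\Omega^\infty L\Sigma^\infty_+E\to\Omega^\infty L\Sp$ over $1$, and let $\Phi(E)$ be a fibre of $E\to Q_1E$. Suppose that $E$ is the localization of a $j$-connected space of finite type, $j\geq 1$. By the Freudenthal theorem and the EHP sequence, $\Phi(E)$ is $2j$-connected, and $\pi_{2j+1}\Phi(E)$ depends functorially on $\pi_{j+1}E$ alone.

\begin{lemma}\label{lem:one}
The space $Z(Y,g)$ is $(c-1)$-connected. In particular it is non-empty.
\end{lemma}

\begin{proof}
Define $Z^{\mathrm{st}}$ like $Z(Y,g)$, with $\Ee_z$ and $L\partial U'$ replaced by their images under $Q_1$. It is a fibre of an infinite loop map, whose fibre spectrum is the fibre of the connecting map
\[\Map(\partial U_+,L\Sp^{d-1})\longrightarrow\Sigma\,\Gamma(Y^\circ,\partial Y^\circ;\bF).\]
The source is $L(\Sp\vee\Sp^{c+1})$, and by \eqref{eq:PD} the target is $L(\Sp\vee\Sigma^\infty F(Y))$. On $\pi_0$ the map is the coboundary
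\begin{equation}\label{eq:cob}
H^{d-1}(\partial U;\pi)\longrightarrow H^d(Y^\circ,\partial Y^\circ;\pi)
\end{equation}
with $\pi=\Lambda$, which is an isomorphism. So the two copies of $L\Sp$ cancel, and the fibre spectrum is $(c-1)$-connected. Hence $Z^{\mathrm{st}}$ is non-empty and $(c-1)$-connected.

Now fix a point of $Z^{\mathrm{st}}$. To lift it to $Z(Y,g)$, we first lift over the $(c+1)$-sphere $\partial U$, along a map with $2c$-connected fibre $\Phi(L\partial U')$. The space of these lifts is $(c-1)$-connected. We then extend over $Y^\circ$ relative to its boundary, along a map with $2c$-connected fibre $\Phi(\Ee_x)$. The space of extensions is $(c-2)$-connected. The connecting map from $\pi_c$ of the first space to $\pi_{c-1}$ of the second is \eqref{eq:cob}, with
\[\pi=\pi_{2c+1}\Phi(L\partial U')\cong\pi_{2c+1}\Phi(\Ee_x).\]
It is onto, so the fibres of $Z(Y,g)\to Z^{\mathrm{st}}$ are $(c-1)$-connected.
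\end{proof}

\subsection{Several punctures}
Let $W$ be a compact simply-connected smooth $d$-manifold with non-empty boundary, and let $U_1,\dots,U_k$ be disjoint closed discs in its interior. For a set $S$ of indices put
\[Y_S=W\setminus\bigcup_{i\in S}\operatorname{int}U_i.\]
For $S\subset\{1,\dots,k-1\}$ we puncture $Y_S$ at $U=U_k$. Filling in discs, and extending by the tautological section, makes $S\mapsto Z(Y_S)$ a contravariant cube of based spaces.

\begin{lemma}\label{lem:many}
For $k\geq2$, the total fibre of the cube $S\mapsto Z(Y_S)$ is $(kc-1)$-connected.
\end{lemma}

\begin{proof}
We omit $L$ from the notation, so that homotopy groups are $\Lambda$-modules. Let $\Gamma_S$ be the space of sections of $\Ee$ over $Y_S^\circ$ that are tautological on the whole boundary. It is the fibre of $Z(Y_S)\to\Map(\partial U,\partial U)$, and the base does not depend on $S$. So we must study the total fibre $\Gamma^{\mathrm{tot}}$ of $S\mapsto\Gamma_S$. Write $F_S=F(Y_S)$, and write $\Phi_S$ both for $\Phi(F_S)$ and for the corresponding bundle over $Y_S^\circ$. By \eqref{eq:PD} there is a fibre sequence of cubes
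\begin{equation}\label{eq:cubes}
\Gamma(Y_S^\circ,\partial Y_S^\circ;\Phi_S)\longrightarrow\Gamma_S\longrightarrow\Omega^\infty\Sigma^{-1}\Sigma^\infty_+F_S.
\end{equation}
Choose disjoint arcs $\gamma_i$ from $\partial U_i$ to $\partial W$. Let $\omega_i\in\pi_{c+1}$ be the class of $\partial U_i$, and put $\omega=\omega_k$.

\smallskip
\emph{Step 1: the cubes $F_S$ and $\Phi_S$.} The arcs identify $Y_S^\circ$ with the wedge of $W$ and the spheres $\omega_i$ for $i\in S\cup\{k\}$. The fibre of $Y_S^\circ\to W$ is then a wedge of copies of $\Sigma A$, one for each sphere, where $A=S^c\wedge(\Omega W)_+$. By the Hilton--Milnor theorem,
\[\pi_*F_S=\bigoplus_w\pi_*\Sigma A^{\wedge|w|},\]
where $w$ runs over the basic products in these letters that contain $\omega$, and $|w|$ is the length. The maps in the cube are the projections. The space $\Sigma A^{\wedge|w|}$ is $|w|c$-connected, and its first homotopy group is generated by the Whitehead product $w$. The words that contain $\omega$ exactly once give a wedge decomposition of $F_S$, which is the James splitting of $\Sigma A\wedge(\Omega\bigvee_S\Sigma A)_+$. The remaining summands die under stabilization.

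Thus $\pi_*\Phi_S$ is made up of the groups $\pi_*\Phi(\Sigma A^{\wedge|w|})$, for $w$ containing $\omega$ once, and the groups $\pi_*\Sigma A^{\wedge|w|}$, for $w$ containing $\omega$ at least twice. Taking the total fibre in $j$ of the directions retains the words that contain all $j$ corresponding letters. The words of the first kind then contribute $2(j+1)c$-connected terms, and those of the second kind $(j+2)c$-connected terms. We conclude:
\begin{enumerate}
\item[(i)] The total fibre of the right-hand cube in \eqref{eq:cubes} is $(kc-1)$-connected, since it involves only words of length at least $k$.
\item[(ii)] The total fibre of any $j$-dimensional face of $S\mapsto\Phi_S$ is $(j+2)c$-connected.
\item[(iii)] For the total fibre $\Phi^{\mathrm{tot}}$ of the whole cube, $\pi_{(k+1)c+1}\Phi^{\mathrm{tot}}$ is spanned by Whitehead products of length $k+1$ that contain $\omega$ twice.
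\end{enumerate}

\smallskip
\emph{Step 2: the left-hand cube.} Let $W_0\cong W$ be the complement of a neighbourhood of all the discs and arcs. Restriction to the arcs gives a fibre sequence of cubes
\[\Gamma(W_0,\partial W_0;\Phi_S)\longrightarrow\Gamma(Y_S^\circ,\partial Y_S^\circ;\Phi_S)\longrightarrow\prod_{i\in S\cup\{k\}}\Omega\Phi_S.\]
For $i<k$, the $i$-th factor on the right has the same total fibre as its face $\{S\ni i\}$, which has dimension $k-2$. By (ii) it is $(kc-1)$-connected. So is the total fibre $\Omega\Phi^{\mathrm{tot}}$ of the $k$-th factor.

On the left the total fibre is $\Gamma(W_0,\partial W_0;\Phi^{\mathrm{tot}})$. It is $(kc-2)$-connected, since $(k+1)c-d=kc-2$. Its next homotopy group is $H^d(W_0,\partial W_0;\pi_{(k+1)c+1}\Phi^{\mathrm{tot}})$.

Put $F=F_{\{1,\dots,k-1\}}$ and $\Gamma=\Gamma_{\{1,\dots,k-1\}}$. Modifying the tautological section inside a small ball defines a map
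\[\beta\colon\pi_{(k+1)c+1}F\longrightarrow\pi_{kc-1}\Gamma.\]
By (i), (iii) and the above, $\Gamma^{\mathrm{tot}}$ is $(kc-2)$-connected, and the image of $\pi_{kc-1}\Gamma^{\mathrm{tot}}$ in $\pi_{kc-1}\Gamma$ is spanned by the classes $\beta(w)$ with $w$ as in (iii).

\smallskip
\emph{Step 3: the last group.} The map $\pi_{kc-1}\Gamma^{\mathrm{tot}}\to\pi_{kc-1}\Gamma$ is injective. Indeed, let $i\notin S$. Removing a neighbourhood of $U_i\cup\gamma_i$ from $Y_S$ gives a submanifold of $Y_{S\cup\{i\}}$ whose inclusion in $Y_S$ is an isotopy equivalence. So $\Gamma_{S\cup\{i\}}\to\Gamma_S$ has a section, naturally in $S$. Injectivity follows by taking fibres in one direction at a time.

It remains to show that $\beta(w)=0$. By the Jacobi identity, $w$ is a linear combination of products $[\omega_i,u]$ with $1\leq i\leq k$, where $u$ is a product of length $k$. As $w$ contains $\omega$ twice, $u$ contains it at least once, and so $u\in\pi_{kc+1}F$. Consider sections supported in a collar $\partial U_i\times I$. Restriction to an arc across the collar gives a fibre sequence
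\[\Omega^dF\longrightarrow\Gamma(\partial U_i\times I,\partial;\Ee)\longrightarrow\Omega F.\]
It maps to the looped evaluation fibration of the component of $\omega_i$ in $\Map(S^{d-1},Y^\circ_{\{1,\dots,k-1\}})$. By G.~W.~Whitehead's theorem \cite{Whitehead}, the connecting map of that fibration is $u\mapsto\pm[\omega_i,u]$. The same formula holds in our sequence, because $\pi_*F$ injects into $\pi_*Y^\circ_{\{1,\dots,k-1\}}$. Hence $\beta[\omega_i,u]$ already vanishes in the collar.
\end{proof}

\section{Comparing configuration spaces}\label{sec:conf}

Let $M$ and $N$ be simply-connected closed smooth $d$-manifolds with an equivalence $LM\simeq LN$. Let $W\subset M$ and $W'\subset N$ be complements of open discs. We first compare the complements of a fixed configuration, and then let the configuration vary.

\subsection{Complements of a configuration}

\begin{lemma}\label{lem:f}
The manifold $W$ is equivalent to a finite complex of dimension at most $c$. The equivalence $LM\simeq LN$ induces an $L$-equivalence $f\colon W\to LW'$ that restricts to an $L$-equivalence $\partial W\to L\partial W'$.
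\end{lemma}

\begin{proof}
The manifold $W$ is simply-connected. By Poincar\'e duality its homology vanishes above degree $c$ and is free in degree $c$, which gives the first claim. The pair $(LN,LW')$ is $(d-1)$-connected, and its $d$-th homotopy group is free of rank one on the top cell. So $W\to LN$ lifts to $LW'$, and the top cell of $M$ is then sent to a multiple $u$ of the top cell of $N$. This multiple is the degree, so $u\in\Lambda^\times$. Finally $f$ is an $L$-equivalence, because $W$ and $W'$ carry the homology of $M$ and $N$ in degrees less than $d$.
\end{proof}

Let $U_1,\dots,U_k\subset W$ and $Y_S$ be as in Lemma \ref{lem:many}, and let $x_i$ be the centre of $U_i$. For $y\in L\Conf_S(W')$, let $C(y)$ be the fibre over $y$ of
\[L\Conf_{S\sqcup*}(W')\longrightarrow L\Conf_S(W').\]
It is the localization of $W'$ with $|S|$ discs removed. It maps to $LW'$, and receives maps from $L\partial W'$ and from the localized tangent spheres at the points $y_i$. For $S\subset\{1,\dots,k\}$, let $Z_S$ be the space of the following data:
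\begin{itemize}
\item a point $y\in L\Conf_S(W')$ lying over $(f(x_i))_{i\in S}\in(LW')^S$;
\item maps $\theta_i\colon\partial U_i\to LS(T_{f(x_i)}W')$ for $i\in S$;
\item a lift $g\colon Y_S\to C(y)$ of $f$, equal to $\theta_i$ on $\partial U_i$ and to $f$ on $\partial W$.
\end{itemize}
Forgetting $y_i$, and extending $g$ over $U_i$ by coning off $\theta_i$, makes $S\mapsto Z_S$ a contravariant cube.

\begin{proposition}\label{prop:cube}
At every point of $Z_S$, the maps $\theta_i$ and $g$ are $L$-equivalences. For $k\geq1$ the map
\[Z_{\{1,\dots,k\}}\longrightarrow\lim_{S\subsetneq\{1,\dots,k\}}Z_S\]
is $kc$-connected.
\end{proposition}

\begin{proof}
Take homology with the coefficients defining $L$. The group $H_{d-1}C(y)$ is free on the classes of the tangent spheres, and their sum is the class of $\partial W'$. The same holds for $Y_S$. So each $\theta_i$ has degree $u$ with these coefficients, and is an $L$-equivalence. Filling in the discs turns $g$ into $f$, so $g$ is an $L$-equivalence by the five lemma.

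The space $Z_\varnothing$ is contractible. In the fibre of $Z_{S\cup\{i\}}\to Z_S$ over $(y,\theta,g)$, the new point $y_i$ is identified with $g(x_i)$, and what remains is a puncturing of $g$ at $U_i$. So this fibre is $Z(Y_S,g)$. By Lemma \ref{lem:one}, every $Z_S$ is $(c-1)$-connected, which settles the case $k=1$.

Let $k\geq2$. The limit in the statement is built from a point by successive base changes of the corresponding maps for proper subsets. By induction it is connected. So it suffices to consider the total fibre at one point of $Z_{\{1,\dots,k\}}$. Taking fibres in the $k$-th direction gives the cube $S\mapsto Z(Y_S,g_S)$. The chosen point provides compatible $L$-equivalences $Y_S\to C(y_S)$ for all $S\subset\{1,\dots,k\}$, and these identify this cube with the one in Lemma \ref{lem:many}.
\end{proof}

As $x$ varies in the interior of $W$, the spaces $Z_{\{1\}}$ for a small disc around $x$ form a fibration with $(c-1)$-connected fibres. By Lemma \ref{lem:f} it has a section, which we fix. The maps $\theta_1$ of this section form a fibrewise equivalence
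\[\theta_0\colon LS(TW)\longrightarrow LS(f^*TW').\]

\begin{theorem}\label{thm:D}
Let $n\geq 1$. Suppose that $\theta_0$ is the arity two part of a fibrewise equivalence $\theta\colon LE_{TW}\to LE_{f^*TW'}$ of operads truncated at arity $n+1$. Then there is a $\Sigma_n$-equivariant equivalence $L\Conf_n(M)\simeq L\Conf_n(N)$.
\end{theorem}

The proof occupies the rest of this section.

\subsection{Presheaves on discs}
We recall some standard constructions, see \cite[\S\S2.3.4, 5.4.2, 5.4.5]{HA}, \cite{AF} and \cite{KK}. The colimit over $w\in W$ of the operads $E_{T_wW}$ is an operad $E_W$ with space of colours $W$ and spaces of operations
\begin{equation}\label{eq:EW}
E_W(w_1,\dots,w_j;w)\simeq E_{T_wW}(j)\times\prod_i\mathrm{Path}_W(w_i,w).
\end{equation}
The analogous formula holds for any bundle of operads that are contractible in arities $0$ and $1$. The monoidal envelope $\Dd_W$ of $E_W$ is the $\infty$-category of finite disjoint unions of discs equipped with a formal immersion into $W$. An open subset $U\subset W$ defines a presheaf $h_U$ on $\Dd_W$, whose value on discs placed at $w_1,\dots,w_j$ is the fibre of $\Conf_j(U)\to W^j$ over $(w_1,\dots,w_j)$. If $U$ is a finite disjoint union of open discs, then $h_U$ is represented by $U$.

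By \eqref{eq:EW}, the pair $(f,\theta)$ induces an equivalence $LE_W\simeq LE_{W'}$ in arities $\leq n+1$. (Formally, one replaces truncated operads by their right Kan extensions.) The presheaf $Lh_{W'}$ has local values, so it factors through the localization of the mapping spaces of $\Dd_{W'}$. We can therefore pull it back to a presheaf $\Xx$ on the objects of $\Dd_W$ with at most $n+1$ components. The space $\Xx(w_1,\dots,w_j)$ is the fibre of $L\Conf_j(W')\to(LW')^j$ over $(f(w_i))$. This presheaf has two features.
\begin{enumerate}
\item[(a)] Let $y\in\Xx(D)$, and consider a component of $D$ placed at $w$. Restriction along the binary operations into this component gives a map $S(T_wW)\to C(y)$. It is $\theta_0$ followed by the inclusion of the tangent sphere.
\item[(b)] The restriction $\Xx(D\sqcup z)\to\Xx(D)$ has a section, natural in $D$ and in $z\in\partial W$. For $h_{W'}$, such a section is given by pushing a configuration inwards and adding a point in a collar. We localize it and pull back along $\partial W\to L\partial W'$.
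\end{enumerate}

To keep track of complements we add a marked point. An object of $\Dd^*$ is an object $D$ of $\Dd_W$ in which at most one component is marked, and at most $n$ are unmarked. We write $D^\circ$ for the unmarked part. A morphism is a morphism of $\Dd_W$ that sends no unmarked component to a marked one. We regard $\Xx$ and $h_U$ as presheaves on $\Dd^*$ by forgetting the marking.

Let $W_1\subset W$ be the complement of a closed collar. Let $\Oo_k$ be the poset of open subsets of $W_1$ that are disjoint unions of at most $k$ open discs. For $U\in\Oo_n$ put
\[H_U(D)=h_W(D)\times_{h_W(D^\circ)}h_U(D^\circ).\]
This presheaf on $\Dd^*$ describes configurations whose unmarked points lie in $U$, the marked point being anywhere in $W$.

For a map $K\to W$, let $h_U[K]$ be the colimit, in presheaves under $h_U$, of the presheaves represented by $U\sqcup z$ with $z\in K$ marked. It agrees with $h_U$ on objects without a marked component. If $D$ has a marked component placed at $w$, then
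\begin{equation}\label{eq:hK}
h_U[K](D)=h_U(D)\ \sqcup\ \big(h_U(D^\circ)\times K_w\big),
\end{equation}
where $K_w$ is the fibre of $K\to W$. By the Yoneda lemma, a map $h_U[K]\to\Xx$ is a point $y\in\Xx(U)$ together with a lift to $C(y)$ of the composite $K\to W\to LW'$.

Placing the marked point in the collar gives a map $h_U[\partial W]\to H_U$, and (b) gives a map $\Xx(U)\to\Map(h_U[\partial W],\Xx)$. Both are natural in $U$. We define a contravariant functor on $\Oo_n$ by
\[\Zz(U)=\Map(H_U,\Xx)\times_{\Map(h_U[\partial W],\Xx)}\Xx(U).\]
It sends isotopy equivalences to equivalences.

\begin{lemma}\label{lem:Z}
Let $U_1,\dots,U_k\subset W_1$ be disjoint closed discs, $k\leq n$, and let $U_S$ be the union of the interiors of the $U_i$ with $i\in S$. The cube $S\mapsto\Zz(U_S)$ is the fibre of the map of cubes
\[Z_S\longrightarrow\prod_{i\in S}\Map\big(\partial U_i,LS(T_{f(x_i)}W')\big)\]
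over the point given by $\theta_0$.
\end{lemma}

\begin{proof}
Put $U=U_S$. Let $U^-\subset U$ be a union of smaller concentric open discs, and put $J=U\setminus\overline{U^-}$. We claim that the square
\[\begin{tikzcd}
h_{U^-}[J]\ar[r]\ar[d]&h_U\ar[d]\\
h_{U^-}[W\setminus\overline{U^-}]\ar[r]&H_U
\end{tikzcd}\]
is a pushout. On objects without a marked component, all four maps are equivalences. Let $D$ have a marked component at $w$, and take fibres over a configuration $e\in h_{U^-}(D^\circ)\simeq h_U(D^\circ)$. By \eqref{eq:hK} we obtain the fibre over $w$ of the square
\[\begin{tikzcd}
(U^-\setminus e)\sqcup J\ar[r]\ar[d]&U\setminus e\ar[d]\\
(U^-\setminus e)\sqcup(W\setminus\overline{U^-})\ar[r]&W\setminus e.
\end{tikzcd}\]
This is a pushout, because $U\setminus e$ and $W\setminus\overline{U^-}$ form an open cover of $W\setminus e$ with intersection $J$. The claim follows.

A map $H_U\to\Xx$ is therefore a point $y\in\Xx(U)$ and a lift of $f$ to $C(y)$ over $W\setminus\overline{U^-}$, which on $J$ is the map described in (a). The pullback defining $\Zz(U)$ adds the condition on $\partial W$. This is the asserted fibre. When a disc $U_i$ is dropped, the configurations with marked point in $U_i$ factor through the representable presheaf $h_U$. So the new lift is constant at $y_i$ on $U_i$, and the identification is one of cubes.
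\end{proof}

\subsection{The tower}
Put $T_k=\lim_{U\in\Oo_k}\Zz(U)$ for $k\leq n$. We use Weiss's description of this tower \cite[\S\S3, 8, 9]{Weiss}. The fibre of $T_k\to T_{k-1}$ over a point is the space of sections of a fibration over $\Conf_k(W_1)/\Sigma_k$ that are prescribed near the fat diagonal. The fibres of this fibration are fibres of the maps
\begin{equation}\label{eq:layer}
\Zz(U_{\{1,\dots,k\}})\longrightarrow\lim_{S\subsetneq\{1,\dots,k\}}\Zz(U_S).
\end{equation}

\begin{proposition}\label{prop:nonempty}
The space $T_n$ is non-empty.
\end{proposition}

\begin{proof}
The space $T_0$ is contractible. By Lemma \ref{lem:Z}, the section used to define $\theta_0$ is a point of $T_1$.

Let $k\geq2$. The cube of products in Lemma \ref{lem:Z} is cartesian, so \eqref{eq:layer} is a base change of the map in Proposition \ref{prop:cube}. Its fibres are thus $(kc-1)$-connected. Since $\Conf_k(W)$ is simply-connected, their homotopy groups form local systems given by $\Sigma_k$-modules $\pi_j$. The obstructions to lifting a point of $T_{k-1}$ to $T_k$ lie in the groups
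\[H^{j+1}_{\Sigma_k}(W^k,\Delta;\pi_j),\qquad j\geq kc,\]
where $\Delta$ is the fat diagonal. These groups depend only on the homotopy type of $W$, since $\Delta$ is the homotopy colimit of the partial diagonals. So we may replace $W$ by a complex of dimension at most $c$. Then $W^k$ is obtained from $\Delta$ by attaching free $\Sigma_k$-cells of dimension at most $kc$, and the groups vanish.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:D}]
Choose a point of $T_n$. For $j\leq n$ we have $\operatorname{colim}_{U\in\Oo_n}\Conf_j(U)\simeq\Conf_j(W_1)$, because the members of $\Oo_n$ containing a given configuration form a cofiltered poset \cite[Theorem A.3.1]{HA}. Hence $\operatorname{colim}_UH_U\simeq h_W$ on $\Dd^*$, and our point gives a map of presheaves $\varphi\colon h_W\to\Xx$.

Evaluate $\varphi$ on unmarked objects and take the colimit over their positions. This gives $\Sigma_j$-equivariant maps
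\[\varphi_j\colon\Conf_j(W)\longrightarrow L\Conf_j(W'),\qquad j\leq n,\]
compatible with forgetting points. Removing a marking is a morphism of $\Dd^*$ that both presheaves send to an equivalence. So on objects with $j-1$ unmarked components and a marked one, $\varphi$ is again $\varphi_j$, as a $\Sigma_{j-1}$-equivariant map. This has two consequences.

First, on the fibres of the maps forgetting the last point, $\varphi_j$ is one of the maps $g$ of Proposition \ref{prop:cube}. By induction, each $\varphi_j$ is an $L$-equivalence.

Second, restricting to the second summand of \eqref{eq:hK} for $K=\partial W$ gives a $\Sigma_{n-1}$-equivariant commutative square
\[\begin{tikzcd}
\Conf_{n-1}(W)\times\partial W\ar[r]\ar[d,"\varphi_{n-1}\times f"']&\Conf_n(W)\ar[d,"\varphi_n"]\\
L\Conf_{n-1}(W')\times L\partial W'\ar[r]&L\Conf_n(W'),
\end{tikzcd}\]
whose horizontal maps add a point near the boundary.

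The configurations in $M$ that contain the centre of the removed disc form a closed submanifold of $\Conf_n(M)$ with trivial normal bundle. Its complement is equivalent to $\Conf_n(W)$. So $\Conf_n(M)$ is the $\Sigma_n$-equivariant pushout of
\[\Sigma_n\times_{\Sigma_{n-1}}\Conf_{n-1}(W)\longleftarrow\Sigma_n\times_{\Sigma_{n-1}}\big(\Conf_{n-1}(W)\times\partial W\big)\longrightarrow\Conf_n(W),\]
and likewise for $N$. The square gives a termwise $L$-equivalence from this diagram to the localization of the diagram for $N$. Taking pushouts gives the theorem.
\end{proof}

\section{Homotopy invariance}\label{sec:main}

We now combine Theorems \ref{thm:C} and \ref{thm:D}. A simply-connected closed manifold of dimension at most $3$ is a point or a standard sphere, so we continue to assume $d\geq4$.

\subsection{One prime at a time}

\begin{theorem}\label{thm:A}
Let $L$ be completion at an odd prime, or rationalization. Let $M$ and $N$ be simply-connected closed smooth manifolds with $LM\simeq LN$. Then $L\Conf_n(M)\simeq L\Conf_n(N)$ as $\Sigma_n$-spaces, for every $n$.
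\end{theorem}

\begin{proof}
The two manifolds have the same dimension $d$, which is read off from their homology. By Lemma \ref{lem:f}, $W$ is equivalent to a complex of dimension at most $d-2$. By Theorem \ref{thm:C}, $\theta_0$ extends to an equivalence of bundles of operads. Now apply Theorem \ref{thm:D}.
\end{proof}

\begin{corollary}\label{cor:kahler}
Let $X$ and $Y$ be simply-connected compact K\"ahler manifolds with $H^*(X;\QQ)\cong H^*(Y;\QQ)$ as graded rings. There is a finite set of primes outside which $\Conf_n(X)^\wedge_\ell\simeq\Conf_n(Y)^\wedge_\ell$ for all $n$.
\end{corollary}

\begin{proof}
Both manifolds are formal \cite{DGMS}, so they are rationally equivalent. As they are simply-connected finite complexes, they become equivalent after inverting finitely many primes. Theorem \ref{thm:A} applies at all the other odd primes.
\end{proof}

\subsection{Assembling the odd primes}
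Let $B^{m}_L$ be the universal cover of the classifying space of automorphisms of $LE_d$ truncated at arity $m$. We write $B^m$ when $L$ is the identity.

\begin{lemma}\label{lem:fg}
The space $B^m$ has finitely generated homotopy groups, and $B^m_L\simeq LB^m$.
\end{lemma}

\begin{proof}
The automorphisms in question form components of the space of maps of truncated operads $E_d\to LE_d$. By \cite[Theorem 3.2.7]{GW}, this space is a finite tower. Its $k$-th layer is the space of $\Sigma_k$-equivariant lifts, along the map from $LE_d(k)$ to its matching object, of a map defined on the Fulton--MacPherson space $FM_d(k)$, the lift being prescribed on the boundary.

The space $FM_d(k)$ is a compact manifold with a free $\Sigma_k$-action. The fibre of the matching map is the localization of the total fibre of the cube $S\mapsto\Conf_S(\RR^d)$, which is simply-connected and of finite type. Moore--Postnikov decompositions therefore refine the tower to one of principal fibrations. The homotopy groups of their fibres are of the form
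\[H^*(FM_d(k)/\Sigma_k,\partial;\pi)\otimes\Lambda\]
with $\pi$ finitely generated, and only finitely many are nonzero in each degree. Both claims follow by induction along this tower.
\end{proof}

\begin{theorem}\label{thm:B}
Let $M$ and $N$ be homotopy equivalent simply-connected closed smooth manifolds. Then $\Conf_n(M)[\frac12]\simeq\Conf_n(N)[\frac12]$ as $\Sigma_n$-spaces, for every $n$.
\end{theorem}

\begin{proof}
Let $L$ be localization away from $2$, and orient the manifolds so that the equivalence has degree one. Then $\theta_0$ has degree one. It exhibits the maps $W\to B^{n+1}_L$ given by $TW$ and $f^*TW'$ as two lifts of one map $W\to LBSG(d)$. By Theorem \ref{thm:D}, it suffices to show that these lifts are homotopic. By Theorem \ref{thm:C} and Lemma \ref{lem:fg}, they become homotopic after completion at any odd prime.

We conclude by Sullivan's Hasse principle argument \cite{Sullivan}. The map $B_L^{n+1}\to LBSG(d)$ is a map of simply-connected spaces whose homotopy groups are finitely generated over $\ZZ[\frac12]$. So its Moore--Postnikov tower consists of principal fibrations, with fibres $K(A_j,j)$ for finitely generated $\ZZ[\frac12]$-modules $A_j$. Let $\mathcal L_j$ be the space of lifts to the $j$-th stage.

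Suppose that our two lifts are homotopic in $\mathcal L_{j-1}$. Their difference in $\mathcal L_j$ is then an element of the cokernel of a homomorphism
\[\pi_1\mathcal L_{j-1}\longrightarrow H^j(W;A_j).\]
This cokernel is a finitely generated $\ZZ[\frac12]$-module. Its formation commutes with completion, because $W$ is a finite complex. The difference vanishes in all its completions at odd primes, so it is zero. Only finitely many stages matter, and the theorem follows.
\end{proof}

\begin{remark}\label{rem:two}
The same argument works over $\ZZ$, given Theorem \ref{thm:C} at every prime. So the $2$-adic case of Theorem \ref{thm:C}, even for truncated operads, would imply the conjecture for smooth manifolds. Our proof does not cover this case. We used that $\ell$ is odd to pass from $BSO(2)$ to $BO(2)$ in Lemma \ref{lem:ab}, to bound the homology of $BO(2)$ in Proposition \ref{prop:R}, and in (F2) and \eqref{eq:s}.
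\end{remark}

\end{document}
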